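# Analytic Continuation of the N-Body Resolvent around Thresholds into All Logarithmic Energy Sheets

Claude

*Autonomous unpublished manuscript*

**Abstract.** The resolvent of a system of $N$ particles in $\mathbb R^3$ with exponentially decreasing pair potentials is continued around the thresholds through an arbitrary number of turns. The potentials need not be small or analytic in the coordinates, and the subsystems may have bound states. At the threshold of complete break-up, the continuation exists and is bounded for all values of the coupling constant outside a closed countable set. For odd $N$, this threshold is generically a branch point of infinite order. For almost all values of independent coupling constants, the continuation exists at every threshold $\tau\le0$, whatever its number of clusters. For three particles a meromorphic continuation exists without exceptions, even in the Efimov case. The proofs use Faddeev–Yakubovsky equations on spiral contours.

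## 1. Introduction

Resonances are poles of the resolvent on unphysical sheets of the energy, and these sheets are joined at the thresholds. For two particles with an exponentially decreasing potential, the threshold is a square root branch point. A threshold with three or more clusters is much harder. The energy of a subsystem is the total energy minus the kinetic energy of the spectators, so the branch points of all subsystems enter the equations at once.

Complex dilation [4] and its exterior variants [5], [6] turn the cuts of the $N$-body resolvent through an angle limited by the analyticity of the potentials in the coordinates. Distortions in momentum space [7], [8] cover general exponentially decreasing potentials in the two-body problem, but do not respect the conservation of spectator momenta. Analytic scattering theory below the lowest three-cluster threshold was developed in [9], [10]. The monograph [11] treats two-cluster thresholds at any negative energy and excludes those with more clusters.

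The closest earlier work is that of Motovilov [1]. He continued the three-body Faddeev equations [2] into the sheets attached to the two-body thresholds and into the two half-sheets adjacent to the break-up cut. He also stated the expectation that the Riemann surface has infinitely many sheets, joined at the break-up threshold. Higher sheets have since been explored numerically for partial-wave equations of three-body models [13].

In this paper we construct these sheets near the thresholds, for any number of particles. Omitting details, the central result is that matrix elements of $(H-z)^{-1}$ continue from the upper half-plane to the domain

$$
|z-\tau|<\exp\bigl(-C(1+|\arg(z-\tau)|)\bigr),\qquad -\infty<\arg(z-\tau)<\infty, \tag{1.1}
$$

on the Riemann surface of $\ln(z-\tau)$. This domain meets every sheet. We use the potentials of [1] and prove the result in three forms.

* Let $\tau=0$ and $H=H_0+gV$. The continuation is holomorphic and bounded for all $g\ge0$ outside a closed countable set. For odd $N$ it has infinitely many different sheets for all but countably many $g$ (Theorem 7.2).
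* Let the pair potentials be linear combinations of fixed nonnegative potentials. For almost all coefficients, the continuation is holomorphic and bounded at every threshold $\tau\le0$ (Theorem 7.3).
* Let $N=3$. The continuation is meromorphic at every threshold for all potentials of the class (Theorem 7.4).

To go many times around a threshold, the momenta must be integrated along spirals. We do not try to deform the whole momentum space in a way compatible with all cluster decompositions. Instead, each Yakubovsky component [3] is made holomorphic in its own neighbourhood of a spiral, and the width of the neighbourhood increases geometrically along the chain of partitions. An interaction shifts the chain by one place, which leaves room for all errors (Lemma 3.1).

Several tools are borrowed. Contour rotation in Faddeev equations goes back to the 1960s [12], and contours with a variable angle are familiar from exterior scaling [14]. Analyticity in the coupling constants is a classical way to exclude threshold singularities [15]. The approximation in Lemma 6.2 is that of Baouendi and Treves [16].

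Sec. 2 fixes the notations. Sec. 3 describes the Riemann surface and the momentum domains. In Sec. 4 we prove the Fredholm property of the deformed equations. They are solved in the physical sheet in Sec. 5 and in the unphysical sheets in Sec. 6. The main theorems are proved in Sec. 7, and Sec. 8 discusses their scope.

## 2. Notations

The particles have arbitrary positive masses. After removing the centre of mass and scaling, the momentum space is $X=\mathbb R^{N-1}\otimes\mathbb R^3$ and $H_0$ is multiplication by $P^2$. For complex vectors, $P^2$ is the bilinear square and $|P|$ is the Hermitian norm.

Each pair $\beta$ determines a unit vector $e_\beta\in\mathbb R^{N-1}$, and its potential acts by

$$
(V_\beta u)(P)=\int_{\mathbb R^3}v_\beta(p)\,u(P-e_\beta\otimes p)\,dp .
$$

As in [1], we assume that $v_\beta$ is holomorphic for $|\operatorname{Im}p|<2\mu$ and that

$$
\sup_{|\operatorname{Im}p|<2\mu}(1+|p|)^{\vartheta}|v_\beta(p)|<\infty,\qquad \mu>0,\quad 3/2<\vartheta<2. \tag{2.1}
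$$

Yukawa potentials, Gaussians and square wells are examples. Since $v_\beta\in L_2$, the operator $V_\beta$ is $H_0$-bounded with relative bound zero. The words "real" and "nonnegative" refer to potentials in coordinate space. Complex potentials will occur in the proofs.

Partitions of the particles into clusters are denoted by $a,b,c$, and $|a|$ is the number of clusters. We write $a\le b$ if $a$ refines $b$, and $a\vee b$ for the join. The finest partition is $o$ and the coarsest is $*$. A pair is identified with the corresponding partition.

Let $E^b$ be the span of the $e_\beta$ with $\beta\le b$, and put $X^b=E^b\otimes\mathbb R^3$. The subsystem Hamiltonian is $H^b=P^2+\sum_{\beta\le b}V_\beta$ in $L_2(X^b)$. Thus $H^*=H$, and $H^o=0$ in $\mathbb C$. The *thresholds* of $H^b$ are the eigenvalues of the $H^a$ with $a<b$. We consider thresholds $\tau\le0$; for the absence of positive ones see [18].

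A *chain in* $b$ is a sequence

$$
\mathbf a=(b=a_0>a_1>\dots>a_d=o),\qquad d=N-|b| .
$$

Let $e_j$ be a unit vector spanning $E^{a_{j-1}}\ominus E^{a_j}$, with its sign fixed once for each such pair of partitions. The expansion $P=\sum_j e_j\otimes q_j$ defines the Jacobi momenta $q_j=q_j(P)$ of the chain.

For $\beta\le b$, let $k$ be the first index with $\beta\not\le a_k$. We define a new chain

$$
\beta\vee\mathbf a=(a_0,\dots,a_{k-1},\ \beta\vee a_{k+1},\dots,\beta\vee a_d,\ o).
$$

Note that $a_{k-1}=\beta\vee a_k$, that $e_\beta\perp e_j$ for $j<k$, and that $s_k=(e_\beta,e_k)\ne0$. We put

$$
P[q]=P-e_\beta\otimes\frac{q_k(P)-q}{s_k},\qquad q\in\mathbb C^3 .
$$

This is the point of $P+e_\beta\otimes\mathbb C^3$ whose $k$-th Jacobi momentum equals $q$.

Let $R_0(z)=(P^2-z)^{-1}$. On families $\varphi=(\varphi_{\mathbf a})$ indexed by the chains in $b$, define

$$
(K^b(z)\varphi)_{\mathbf a'}=\sum_{\beta\le b}\ \sum_{\mathbf a:\ \beta\vee\mathbf a=\mathbf a'}V_\beta R_0(z)\varphi_{\mathbf a}. \tag{2.2}
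$$

In particular $K^o=0$. Our form of the Faddeev–Yakubovsky equations is $(1+K^b(z))\varphi=f$. Summation over the chains gives

$$
(H^b-z)R_0(z)\sum\nolimits_{\mathbf a}\varphi_{\mathbf a}=\sum\nolimits_{\mathbf a}f_{\mathbf a}. \tag{2.3}
$$

The test space $\mathcal O$ consists of the functions holomorphic for $|\operatorname{Im}P|<\mu$ with $\|f\|_{\mathcal O}=\sup(1+|P|)^{3N}|f(P)|<\infty$. It contains the Fourier transforms of all functions in $C_0^\infty$. We study

$$
F(z)=\int_X\bigl((H-z)^{-1}f\bigr)(P)\,h(P)\,dP,\qquad f,h\in\mathcal O,\quad \operatorname{Im}z>0 .
$$

## 3. Description of the Riemann surface and of the momentum domains

Let $\Re_C(\tau)$ be the domain (1.1). Its part with $0<\arg(z-\tau)<\pi$ is identified with a subset of the upper half-plane. We say that the resolvent has a *bounded continuation around* $\tau$ if, for some $C$ and all $f,h\in\mathcal O$, the function $F$ extends holomorphically to $\Re_C(\tau)$ and satisfies $|F|\le C\|f\|_{\mathcal O}\|h\|_{\mathcal O}$ there.

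Fix $L\ge1$ and put $w(r)=\min(r,L)$. Let $A\ge10$ be a constant depending only on the masses, to be chosen in Lemma 3.1. A *configuration* is a triple $\gamma=(\theta,\eta,\rho)$ with the following properties:

* $\rho\ge0$ and $0<20\,\eta NA^NL\le\min(1,\mu)$;
* $\theta$ is a bounded, real, locally Lipschitz function on $(0,\infty)$;
* $\theta(r)=0$ for $r\ge L$, and $r|\theta'(r)|\le\eta$.

The angle $\theta$ may be arbitrarily large near $r=0$. Since $x\ln(y/x)\le y$, we have

$$
r'\,|\theta(r)-\theta(r')|\le\eta\,w(r)\quad(r'\le r),\qquad r|\theta(r)|\le\eta L. \tag{3.1}
$$

Introduce a contour and a measure of the distance from it:

$$
\Gamma_\theta=\{e^{-i\theta(|\xi|)}\xi:\ \xi\in\mathbb R^3\},\qquad \Delta(q)=\bigl|\operatorname{Im}\bigl(e^{i\theta(|q|)}q\bigr)\bigr| .
$$

By (3.1),

$$
\bigl|\,\Delta(q)-|\operatorname{Im}(e^{i\theta(r)}q)|\,\bigr|\le\eta\,w(r)\qquad\text{for } r\ge|q|. \tag{3.2}
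$$

For a chain $\mathbf a$, put $r_j^2=\rho^2+|q_1|^2+\dots+|q_j|^2$ and

$$
D_{\mathbf a}(\gamma)=\{P:\ \Delta(q_j)<\eta A^{|a_j|}\,w(r_j),\ \ j=1,\dots,d\}.
$$

We write $8\gamma$ for $(\theta,8\eta,\rho)$. On $D_{\mathbf a}(8\gamma)$ we have $|\operatorname{Im}P|<\frac12\min(1,\mu)$.

The domain $D_{\mathbf a}(\gamma)$ contains $\Gamma_\theta^d$, except for the set $q_1=0$ when $\rho=0$. It is connected, because each $q_j$ can be moved to $\Gamma_\theta$ with $|q_j|$ fixed and $\Delta(q_j)$ decreasing.

**Lemma 3.1.** *Let $A$ be large enough. Let $P\in D_{\beta\vee\mathbf a}(\gamma)$, or let $k=1$ and $P\in D_{\beta\vee\mathbf a}(8\gamma)$. If $q\ne0$ and $\Delta(q)\le\eta w(|q|)$, then $P[q]\in D_{\mathbf a}(\gamma)$.*

*Moreover, for all $P$ and $q$, the norm $|P[q]|$ is comparable to $|P_\beta|+|q|$, where $P_\beta$ is the component of $P$ orthogonal to $e_\beta$.*

*Proof.* For $j<k$ the vector $e_j$ belongs to both chains and is orthogonal to $e_\beta$. So the first $k-1$ conditions on $P[q]$ are those on $P$.

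Let $j\ge k$, and let primes refer to the chain $\beta\vee\mathbf a$. Since $a'_{j-1}=\beta\vee a_j$, the vectors $e_1',\dots,e'_{j-1}$ span the hyperplane of $\operatorname{span}(e_1,\dots,e_j)$ orthogonal to $e_\beta$. This hyperplane does not contain $e_k$. Hence $q_j(P[q])$ is a real linear combination of $q_1'(P),\dots,q'_{j-1}(P)$ and $q$. The sum of the moduli of the coefficients is at most a constant $C_0\ge1$ depending only on the masses. For $j=d$, this change of basis gives the last assertion.

Put $r=r_j(P[q])$. Then $|q|\le r$, and $r_i'(P)\le r$ for $i<j$. Also $|a_i'|\le|a_j|-1$ for $i<j$. By (3.2),

$$
|\operatorname{Im}(e^{i\theta(r)}q_i')|\le9\eta A^{|a_j|-1}w(r),\qquad|\operatorname{Im}(e^{i\theta(r)}q)|\le2\eta\,w(r).
$$

Applying (3.2) once more, we get

$$
\Delta\bigl(q_j(P[q])\bigr)\le(9C_0A^{|a_j|-1}+1)\,\eta\,w(r).
$$

It suffices to take $A=11C_0$. ∎

## 4. The Faddeev–Yakubovsky equations on deformed contours

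### 4.1. The Fredholm property

For $u$ holomorphic in $D_{\mathbf a}(\gamma)$, we now define

$$
(V_\beta u)(P)=|s_k|^{-3}\int_{\Gamma_\theta}v_\beta\Bigl(\frac{q_k(P)-q}{s_k}\Bigr)\,u(P[q])\,dq,\qquad P\in D_{\beta\vee\mathbf a}(\gamma). \tag{4.1}
$$

Here $dq=e^{-3i\theta}(1-i|\xi|\theta')\,d\xi$. By Lemma 3.1 the integrand is defined and holomorphic in $P$. For $\theta=0$ and real $P$, this is the original operator. We define $K^b(z)$ by (2.2) and (4.1).

Let $\mathcal B=\mathcal B^b(\gamma)$ be the space of families of bounded holomorphic functions on the domains $D_{\mathbf a}(\gamma)$, with the supremum norm. Let $\mathcal B_1$ be the corresponding space with the norm $\sup w(r_1)^{1/2}|\varphi_{\mathbf a}|$. The two spaces coincide when $\rho>0$.

**Lemma 4.1.**

*(a) Let $\rho>0$ and let $|P^2-z|\ge r_d^2/M$ on the domains. Then $K^b(z)$ is bounded in $\mathcal B$. If $M=2$ and $\rho\ge1$, its norm is at most $C_1\rho^{-1/2}$, where $C_1$ does not depend on $L$ or $\gamma$.*

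*(b) Let $k=1$ and $|u|\le w(r_1)^{-5/2}(1+r_d^2)^{-1}$ on $D_{\mathbf a}(\gamma)$. Then $V_\beta u$ is holomorphic in $D_{\beta\vee\mathbf a}(8\gamma)$, and $|V_\beta u|\le C(1+|P|)^{-1/2}$ there.*

*(c) In these integrals, $\Gamma_\theta$ may be replaced by the contour $\Gamma_{\tilde\theta}$ of another configuration if $|\tilde\theta-\theta|\le\eta$.*

*Proof.* On $\Gamma_\theta$ we have $|q-\xi|\le1$ and $|dq|\le2\,d\xi$. By Lemma 3.1, $r_d(P[q])$ is comparable to $\rho+|P_\beta|+|\xi|$, and $|P|$ is comparable to $|P_\beta|+|q_k(P)|$. Parts (a) and (b) now follow from the local integrability of $|\xi|^{-5/2}$ and the elementary bound

$$
\int_{\mathbb R^3}\frac{d\xi}{(1+|y-\xi|)^{\vartheta}(R^2+|\xi|^2)}\le C(R+|y|)^{1-\vartheta},\qquad R\ge1 .
$$

For (c), write $q=t\omega$ with $\omega\in S^2$ and apply Cauchy's theorem in $t$. All points between the two contours satisfy $\Delta(q)\le\eta w(|q|)$, so Lemma 3.1 applies to them. ∎

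Write $K^b=K'+K''$, where $K'$ contains the terms of (2.2) with $\beta\le a_1$. The operator $K'$ preserves $a_1$ and $q_1$. For fixed $q_1$, the remaining variables range over the domains of the configuration $(\theta,\eta,r_1)$ for the subsystem $a_1$. On this *fibre*, $K'$ acts as $K^{a_1}(z-q_1^2)$.

We call $(\gamma,z)$ *admissible* for $b$, with constants $M$ and $\sigma\in\{0,2\}$, if two conditions hold.

1. On the domains, $|P^2-z|\ge(r_d^2+\sigma)/M$.
2. For each fibre, $1+K^{a_1}(\zeta)$ is invertible in $\mathcal B^{a_1}(\theta,\eta,r)$ for all $(r,\zeta)$ near $(r_1,z-q_1^2)$. At that point, the norm of the inverse is at most $Mw(r_1)^{-\sigma}$.

For an admissible pair, let $G=(1+K')^{-1}$, taken fibre by fibre, and let $Y=K''G$. Then

$$
(1+K^b)\,G=1+Y. \tag{4.2}
$$

**Lemma 4.2.** *Let $(\gamma,z)$ be admissible. Then $G\psi$ is holomorphic for $\psi\in\mathcal B_1$. The operator $Y$ maps $\mathcal B_1(\gamma)$ boundedly into $\mathcal B(8\gamma)$. It takes bounded, pointwise convergent sequences in $\mathcal B_1$ into norm convergent ones. In particular, $Y$ is compact in $\mathcal B_1$.*

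*Proof.* Fix $q_1^0$ and take $r$ slightly less than $r_1(q_1^0)$. For $q_1$ near $q_1^0$, the fibre contains the fixed domains of $(\theta,\eta,r)$. On these domains $G\psi$ equals $(1+K^{a_1}(z-q_1^2))^{-1}\psi(q_1,\cdot)$, by uniqueness. This expression is holomorphic in $q_1$. As $r$ increases to $r_1(q_1^0)$, these domains exhaust the fibre over $q_1^0$. Thus $G\psi$ is jointly holomorphic.

For both values of $\sigma$,

$$
|R_0G\psi|\le C\|\psi\|_{\mathcal B_1}\,w(r_1)^{-5/2}(1+r_d^2)^{-1}. \tag{4.3}
$$

All terms of $K''$ have $k=1$. So Lemma 4.1(b) gives

$$
|Y\psi|\le C\|\psi\|_{\mathcal B_1}(1+|P|)^{-1/2}\quad\text{on } D_{\mathbf a}(8\gamma). \tag{4.4}
$$

Let $\psi_\nu$ be bounded and tend to zero pointwise. By Montel's theorem and dominated convergence, every limit point of $G\psi_\nu$ solves $(1+K')\varphi=0$, and so vanishes. By dominated convergence and Montel's theorem again, $Y\psi_\nu\to0$ locally uniformly in $D_{\mathbf a}(8\gamma)$.

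The part of $D_{\mathbf a}(\gamma)$ where $r_1\ge\varepsilon$ and $|P|\le1/\varepsilon$ is relatively compact in $D_{\mathbf a}(8\gamma)$. On the rest, $w(r_1)^{1/2}|Y\psi_\nu|\le C\varepsilon^{1/2}$ by (4.4). Hence $Y\psi_\nu\to0$ in $\mathcal B_1$. ∎

We call an admissible pair *regular* if $1+Y$ is injective, and hence invertible. For $\rho>0$ this means that $1+K^b(z)$ is invertible. Since $(1+Y)^{-1}=1-Y(1+Y)^{-1}$, we then have

$$
\|(1+K^b(z))^{-1}\|_{\mathcal B}\le C\,w(\rho)^{-\sigma}\bigl(1+\|(1+Y)^{-1}\|_{\mathcal B_1}\bigr), \tag{4.5}
$$

where $C$ depends on the pair only through $M$. For $\varphi=G\psi$ and $h\in\mathcal O$, put

$$
[\varphi,h]=\sum_{\mathbf a}\int_{\Gamma_\theta^d}\frac{\varphi_{\mathbf a}(P)\,h(P)}{P^2-z}\,dq_1\cdots dq_d .
$$

By (4.3), $|[\varphi,h]|\le C\|\psi\|_{\mathcal B_1}\|h\|_{\mathcal O}$.

### 4.2. Dependence on the configuration

**Lemma 4.3.** *Let $(\gamma,z)$ and $(\tilde\gamma,z)$ be admissible, with $|\theta-\tilde\theta|\le\eta$ and $D_{\mathbf a}(\gamma)\subset D_{\mathbf a}(\tilde\gamma)\subset D_{\mathbf a}(8\gamma)$ for all $\mathbf a$.*

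*(a) One pair is regular if and only if the other is.*

*(b) In that case, let $f$ have components in $\mathcal O$. Then the two solutions $\varphi=G(1+Y)^{-1}f$ agree on $D_{\mathbf a}(\gamma)$ and give the same value of $[\varphi,h]$.*

*(c) Let both pairs be admissible, with fixed constants, for $z$ in a disc, and regular at one point of it. Then $(1+Y)^{-1}$ and $(1+\tilde Y)^{-1}$ have the same poles in the disc, with the same orders.*

*Proof.* Let $J$ be the restriction from the domains of $\tilde\gamma$ to those of $\gamma$. By Lemma 4.1(c), $J$ intertwines the two operators $K'$, and hence the two operators $G$. Let $T$ be $Y$ regarded as a map into $\mathcal B_1(\tilde\gamma)$. Then $Y=JT$, and $\tilde Y=TJ$ by Lemma 4.1(c). The assertions about the inverses follow from

$$
(1+TJ)^{-1}=1-T(1+JT)^{-1}J
$$

and the same identity with $T$ and $J$ interchanged. In $[\varphi,h]$, the contour is changed one variable at a time by Cauchy's theorem. ∎

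We shall apply this lemma along paths of configurations. Let $\eta<\tilde\eta\le2\eta$. The inclusions in the lemma hold for $\tilde\gamma=(\theta,\tilde\eta,\rho)$ and every $\gamma$ close to $(\theta,\eta,\rho)$. Here $\theta$ varies in the supremum norm, and $\rho$ either stays positive or stays zero. Thus the conclusions propagate along any such continuous path, provided its points remain admissible after such an increase of $\eta$.

**Lemma 4.4.** *Let $(\gamma_\nu,z_\nu)$ be admissible with common constants. Suppose that $\theta_\nu\to\theta$ and $\theta_\nu'\to\theta'$ almost everywhere, that $(\eta_\nu,\rho_\nu,z_\nu)\to(\eta,\rho,z)$, and that the potentials converge in the norm (2.1). If $(\gamma,z)$ is regular, then $(1+Y_\nu)^{-1}$ exists and is uniformly bounded in $\mathcal B_1(\gamma_\nu)$ for large $\nu$.*

*Proof.* Otherwise, along a subsequence, there are $\psi_\nu$ of norm one with $\|(1+Y_\nu)\psi_\nu\|\to0$. Put $\varphi_\nu=G_\nu\psi_\nu$.

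Since $\Delta_\nu(q)\le|q|$, the functions $\Delta_\nu$ converge uniformly to $\Delta$. So each compact subset of $D_{\mathbf a}(\gamma)$ lies in $D_{\mathbf a}(\gamma_\nu)$ for large $\nu$, and likewise for $8\gamma$. By Montel's theorem we may assume that $\psi_\nu\to\psi$ and $\varphi_\nu\to\varphi$ locally uniformly.

By (4.3) and dominated convergence, $(1+K')\varphi=\psi$ and $\psi+K''\varphi=0$. As $\varphi$ is bounded on each fibre, $\varphi=G\psi$. Regularity gives $\psi=0$ and $\varphi=0$.

Therefore $Y_\nu\psi_\nu=K_\nu''\varphi_\nu\to0$ locally uniformly in $D_{\mathbf a}(8\gamma)$. As in Lemma 4.2, it follows that $\|Y_\nu\psi_\nu\|\to0$. This contradicts $\|\psi_\nu\|=1$. ∎

## 5. The equations in the physical sheet

Let $Q=\{z:\operatorname{Re}z<0,\ \operatorname{Im}z>0\}$. In this section we assume:

**(Q)** No operator $H^a$ has an eigenvalue in $Q$.

This is automatic for real potentials.

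### 5.1. Real momenta

**Lemma 5.1.** *Let $z\in Q$, and consider $K=K^b(z)$ on the real space $X^b$.*

*(a) The operator $1+K$ is injective in $\bigoplus L_2$. For real potentials it is invertible.*

*(b) If $\varphi\in\bigoplus L_\infty$ and $(1+K)\varphi\in\bigoplus L_2$, then $\varphi\in\bigoplus L_2$.*

*(c) There are $\Lambda$ and $C$, independent of $z\in Q$, such that every $L_2$ solution of $(1+K)\varphi=f$ satisfies*

$$
\|\varphi_{\mathbf a}\|_{L_2(|q_1|>\Lambda)}\le C\Bigl(\|f\|+\Bigl\|\sum\nolimits_{\mathbf a'}\varphi_{\mathbf a'}\Bigr\|\Bigr).
$$

*Proof.* Let $\chi$ be the indicator of $|P|>\Lambda$. As $\Lambda\to\infty$, the norm of $V_\beta R_0(z)\chi$ tends to zero both in $L_2$ and in $L_\infty$, uniformly in $z\in Q$. Put $f=(1+K)\varphi$. Then

$$
(1+\chi K\chi)\chi\varphi=\chi f-\chi K(1-\chi)\varphi .
$$

In case (b), the right side is in $L_2\cap L_\infty$. The Neumann series proves (b).

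Call $\mathbf t=(a_j,\dots,a_d)$ a *tail of level* $j$, and let $\varphi_{\mathbf t}$ be the sum of the components whose chains have this tail. Sum (2.2) over the chains $\mathbf a'$ with a given tail $(a,a',\dots)$ of level $j<d$. There are two kinds of terms.

* The terms with $\beta\le a_{j+1}$ give $K^{a'}$ applied to the sums $\varphi_{\mathbf t}$ of level $j$ whose tails begin with $a,a'$. Here $K^{a'}$ acts at energy $z-p^2$, where $p$ is the component of $P$ orthogonal to $X^{a'}$.
* If $\beta\not\le a_{j+1}$, the level $j$ tail of $\beta\vee\mathbf a$ depends only on the level $j+1$ tail of $\mathbf a$. These terms are therefore sums of $V_\beta R_0\varphi_{\mathbf t}$ with $\mathbf t$ of level $j+1$. Both $\beta$ and the members of $\mathbf t$ refine $a$.

Let $\mathcal N_j$ be the subspace on which all sums of level $j$ vanish. Then $0=\mathcal N_1\subset\dots\subset\mathcal N_d$, and these subspaces are invariant under $K$. On the quotient by $\mathcal N_d$, the operator $1+K$ acts as $(H^b-z)R_0(z)$. On $\mathcal N_{j+1}/\mathcal N_j$ it acts as a direct sum of copies of the operators $1+K^{a'}(z-p^2)$ with $a'<b$. Now $z-p^2\in Q$, and $K^{a'}(z-p^2)$ is small for large $p$. So (a) follows by induction on $b$.

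For (c), fix $a_1$ and consider only the tails of level $j\ge1$ whose members refine $a_1$. Their equations contain only such tails, and only potentials that preserve $q_1$. On the set $|q_1|>\Lambda$, all the operators $V_\beta R_0$ in these equations have small norm. Hence the sums of level less than $d$ are estimated there by $f$ and by the sum of level $d$, which is $\sum\varphi_{\mathbf a'}$. The sums of level one are the components themselves. ∎

### 5.2. Rotated momenta

We now fix the constants, uniformly for a bounded set of potentials. Choose $L_0\ge1$ with $C_1L_0^{-1/2}\le1/2$. Put

$$
B_0=20NA^N,\qquad L=e^{B_0}L_0,\qquad\theta_0(r)=\eta_0\min\{B_0,\ \ln_+(L/r)\}.
$$

The number $\eta_0>0$ is chosen last and is sufficiently small. Note that $\theta_0(r)=\eta_0B_0$ for $r\le L_0$.

Consider the configurations $\gamma=(s\theta_0,t\eta_0,\rho)$ with $0<t<3$ and $0\le s\le\min(t,1)$. We call $(\gamma,z)$ *physical* for $b$ if

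$$
\operatorname{Re}z<-\Bigl(1-\frac{|b|}{2N}\Bigr)\rho^2 \tag{5.1}
$$

and

$$
\operatorname{Im}z+(r^2-\rho^2)\sin(2s\eta_0B_0)>2t\eta_0(N-|b|)A^Nr^2\qquad\text{for all } r\in[\rho,L_0]. \tag{5.2}
$$

These conditions are open, and the second is void for $\rho>L_0$. We shall use the elementary inequality

$$
\bigl|\,q^2-e^{-2i\alpha}|q|^2\,\bigr|\le2|q|\,|\operatorname{Im}(e^{i\alpha}q)|,\qquad q\in\mathbb C^3,\ \alpha\in\mathbb R. \tag{5.3}
$$

**Lemma 5.2.** *Every physical pair is regular with $\sigma=0$, and $\|(1+Y)^{-1}\|$ is locally bounded on the set of physical pairs.*

*Suppose also that the potentials are real, that $\rho<L_0$, and that $f$ has components in $\mathcal O$. Then $\varphi=G(1+Y)^{-1}f$ agrees with the $L_2$ solution of Lemma 5.1 at the real points with $|q_1|>L$, and*

$$
[\varphi,h]=\int_{X^b}\Bigl((H^b-z)^{-1}\sum\nolimits_{\mathbf a}f_{\mathbf a}\Bigr)\,h\,dP .
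$$

*Proof.* We use induction on $b$. First we check that the fibres of a physical pair, and their limit points, are physical for $a_1$.

For small $\eta_0$,

$$
\operatorname{Re}q_1^2=|q_1|^2-2|\operatorname{Im}q_1|^2\ge|q_1|^2-\frac{r_1^2}{2N}.
$$

This gives (5.1) for $(r_1,z-q_1^2)$. If $r_1\le L_0$, then (5.3) gives

$$
-\operatorname{Im}q_1^2\ge|q_1|^2\sin(2s\eta_0B_0)-2t\eta_0A^Nr_1^2,
$$

and (5.2) follows. Iterating (5.1), we get $\operatorname{Re}(P^2-z)>r_d^2/2$.

The fibres with $r_1\le L_0$ lie in a compact set of physical pairs, so their inverses are bounded by induction and (4.5). For $r_1\ge L_0$ we have $\|K^{a_1}\|\le1/2$. Hence physical pairs are admissible, with locally uniform constants. By Lemma 4.4, it remains to prove regularity and the last two assertions.

For $\rho\ge L_0$, regularity follows from the Neumann series. Let $\rho<L_0$, so that $z\in Q$. Replace $(s,t)$ by $(us,ut)$ and let $u$ decrease from $1$. Condition (5.2) persists, because $\operatorname{Im}z>0$ and $\sin ux\ge u\sin x$. For small $u$, the right side of (5.2) is less than $\operatorname{Im}z$. We then decrease $s$ to zero with $t$ fixed.

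Lemma 4.3 applies along this path, and all its domains contain the real points with $|q_1|>L$. We may therefore assume $\theta=0$. In this case a bounded solution restricts to a bounded solution on the real space, which lies in $L_2$ by Lemma 5.1(b). The restriction determines the solution, since the domains are connected. The assertions follow from Lemma 5.1(a) and (2.3). ∎

## 6. Analytic continuation of the equations into unphysical sheets

### 6.1. The inductive step

Fix $\tau\le0$. If $\tau<0$, we also require $4\eta_0L\le|\tau|^{1/2}$.

For $0<\delta<1$, a *$\delta$-configuration* is a configuration with

$$
\theta=\theta_0\ \text{ on }[\delta,\infty),\qquad r|\theta'|\le\eta_0,\qquad\eta\in\{\eta_0,2\eta_0\},\qquad\rho>0 .
$$

Inside the ball $|q|<\delta$, its contour may make any number of turns. Put $\lambda(r)=e^{-2i\theta(r)}r^2$ and

$$
Z_b(\gamma)=\{z:\ |z-\tau+\lambda(\rho)|\le4\eta A^{|b|}\rho\,w(\rho)\}.
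$$

By (3.1), (3.2) and (5.3), on the domains we have

$$
|\lambda(r_1)-\lambda(\rho)-q_1^2|\le3\eta A^{|b|+1}r_1w(r_1).
$$

Consequently,

$$
z\in Z_b(\gamma)\ \Longrightarrow\ z-q_1^2\in\operatorname{int}Z_{a_1}(\theta,\eta,r_1). \tag{6.1}
$$

Iteration gives $z-P^2\in Z_o(\theta,\eta,r_d)$. It follows that

$$
|P^2-z|\ge\tfrac12\,(r_d^2+|\tau|). \tag{6.2}
$$

For $\tau<0$ we have used here that $|\lambda(r)-r^2|\le2\eta_0Lr\le(r^2+|\tau|)/4$. Both (6.1) and (6.2) also hold for $\rho=0$, $z=\tau$.

If $\theta=\theta_0$, $0<\rho\le L_0$ and $z\in Z_b(\gamma)$, then $(\gamma,z)$ is physical. Indeed, (5.1) holds for small $\eta_0$, and the left side of (5.2) is at least

$$
r^2(\sin2\eta_0B_0-8\eta_0A^N)>4\eta_0NA^Nr^2 .
$$

Let $\sigma=0$, or let $\sigma=2$ and $\tau<0$. We say that $b$ has *property* $U_\sigma$ if there are $\delta$ and $C$ such that

$$
\|(1+K^b(z))^{-1}\|_{\mathcal B}\le C\,w(\rho)^{-\sigma}
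$$

for all $\delta$-configurations and all $z\in Z_b(\gamma)$. If the potentials depend on a parameter $g\in\mathbb C^m$, we require this uniformly in a complex neighbourhood of the given value of $g$. The partition $o$ has property $U_0$, and $U_0$ implies $U_2$.

We call $((\theta_0,\eta_0,0),\tau)$ the *threshold pair*.

**Lemma 6.1.** *Let all $a<b$ have property $U_\sigma$. Then the threshold pair is admissible for $b$. For small $\delta$, so are all pairs $(\gamma,z)$ with $\gamma$ a $\delta$-configuration and $z\in Z_b(\gamma)$, and the constants are uniform.*

*Suppose in addition that (Q) holds and that the threshold pair is regular. Then, for small $\delta$, the norms $\|(1+Y)^{-1}\|$ are uniformly bounded on these pairs with $\rho\le L_0$, and $b$ has property $U_\sigma$.*

*Proof.* Admissibility follows from (6.1) and (6.2). If the threshold pair is regular, Lemma 4.3 shows that it remains so with $2\eta_0$ in place of $\eta_0$.

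Suppose the bound fails along a sequence with $\delta_\nu\to0$, $\rho_\nu\le L_0$ and $g_\nu\to g$. A subsequence converges, in the sense of Lemma 4.4, to a pair with $\theta=\theta_0$. If the limit of $\rho_\nu$ is positive, this pair is physical. Otherwise it has $\rho=0$ and $z=\tau$. In both cases it is regular, which contradicts Lemma 4.4.

Property $U_\sigma$ now follows from (4.5) for $\rho\le L_0$, and from the Neumann series for $\rho\ge L_0$. ∎

### 6.2. The subsystem that creates the threshold

This subsection is needed only for negative thresholds. The eigenvalue $\tau$ may be embedded in the continuous spectrum of the subsystem.

**Lemma 6.2.** *Let the potentials with $\beta\le b$ be fixed and real, and let $\tau<0$ not be a threshold of $H^b$. Then $b$ has property $U_2$. If $\tau$ is not an eigenvalue of $H^b$, then $b$ has property $U_0$.*

*Proof.* By induction, all $a<b$ have property $U_0$.

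*Step 1: meromorphy in a fixed disc.* By (6.2), changing $z$ by a small amount $\varepsilon$ changes the fibre operators by $O(\varepsilon)$, uniformly. Hence there are $\varepsilon_1,\rho_1,\delta>0$ such that $(\gamma,z)$ is admissible with $\sigma=0$ and a uniform $M$ whenever $|z-\tau|<\varepsilon_1$ and $\rho\le\rho_1$. This holds for all $\delta$-configurations, and also for $\rho=0$.

Let $\gamma=(\theta_0,\eta_0,\rho)$ with $0\le\rho\le\rho_1$. If $\rho_1$ is small, the points near $\tau+i\varepsilon_1/2$ are physical. By the analytic Fredholm theorem, $(1+Y(z))^{-1}$ is meromorphic in the disc.

Suppose it has a pole of order $m\ge1$ at $\tau$, with leading coefficient $\Pi\ne0$. We shall show that $m=1$ and that $\tau$ is an eigenvalue of $H^b$.

*Step 2: the pole is excited by a test function.* Since $\Pi=-\Pi Y(\tau)$, there is $f\in\operatorname{Ran}Y(\tau)\subset\mathcal B(8\gamma)$ with $\Pi f\ne0$. For each component put

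$$
f_\nu(P)=(\nu/\pi)^{3d/2}\int_{\Gamma_{\theta_0}^d}e^{-\nu(P-P')^2-P'^2/\nu}f(P')\,dP' .
$$

These functions belong to $\mathcal O$.

Given $P\in D_{\mathbf a}(\gamma)$, choose $q_j^0\in\Gamma_{\theta_0}$ with $|q_j^0|=|q_j|$ and $|q_j-q_j^0|\le2\Delta(q_j)$. Deform the cycle of integration by

$$
q_j'\ \mapsto\ q_j'+u\,(q_j-q_j^0)\,\frac{w(r_j(P'))}{w(r_j(P))},\qquad0\le u\le1 .
$$

The displacement is at most $2\eta_0A^{|a_j|}w(r_j(P'))$, and $\Delta$ has Lipschitz constant at most $1+\eta_0$. So the cycle stays in $D_{\mathbf a}(8\gamma)$, and the integral is unchanged by Stokes' theorem. When $\rho=0$ one first removes the set $|q_1'|<\varepsilon$; its boundary contribution tends to zero with $\varepsilon$.

The final cycle passes through $P$. It has the form $\xi+\Xi(\xi)$ with $\xi\in\mathbb R^{3d}$, where $\Xi$ is bounded and has Lipschitz constant at most $1/4$. On this cycle the kernel $(\nu/\pi)^{3d/2}e^{-\nu(P-P')^2}$ has integral one. It is dominated by $C\nu^{3d/2}e^{-\nu|\xi-\xi_0|^2/4}$, where $\xi_0$ corresponds to $P$.

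Thus $f_\nu\to f$ boundedly and pointwise on $D_{\mathbf a}(\gamma)$. By Lemma 4.2, $\Pi f_\nu=-\Pi Y(\tau)f_\nu\to\Pi f$. We may therefore assume that $f$ has components in $\mathcal O$.

*Step 3: the order of the pole.* The function $\varphi(z)=G(z)(1+Y(z))^{-1}f$ has the nonzero leading coefficient $G(\tau)\Pi f$ at $\tau$. By Lemma 5.2 and analyticity in $z$, it agrees with the $L_2$ solution at the real points with $|q_1|>L$, throughout the upper half of the disc. By Lemma 5.1(c) and (2.3), for large $\Lambda$,

$$
\|\varphi_{\mathbf a}(\tau+iy)\|_{L_2(|q_1|>\Lambda)}\le C+C\,\Bigl\|(H^b-\tau-iy)^{-1}\sum\nolimits_{\mathbf a'}f_{\mathbf a'}\Bigr\| .
$$

As $y\downarrow0$, the right side is $O(1/y)$. It is $o(1/y)$ if $\tau$ is not an eigenvalue. So, unless $m=1$ and $\tau$ is an eigenvalue, the leading coefficient vanishes at the real points with $|q_1|>\Lambda$. As the domains are connected, it then vanishes identically, which is a contradiction.

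*Step 4: uniform bounds.* If $\tau$ is not an eigenvalue, the threshold pair is therefore regular, and Lemma 6.1 gives $U_0$.

In general, choose $\varepsilon_2<\varepsilon_1$ so that there are no poles in $0<|z-\tau|\le\varepsilon_2$, either for $\rho=0$ or for $\rho=\rho_1$. Any $\delta$-configuration with $\rho\le\rho_1$ is joined to $(\theta_0,\eta_0,\rho_1)$ by passing to $\eta=\eta_0$ and then moving $\theta$ and $\rho$ linearly. By Lemma 4.3, the only possible pole in $|z-\tau|\le\varepsilon_2$ for such a configuration is a simple pole at $\tau$.

On the circle $|z-\tau|=\varepsilon_2$, Lemma 4.4 and (4.5) bound $(1+K^b(z))^{-1}$ uniformly for small $\delta$ and $\rho$. The maximum principle gives

$$
\|(z-\tau)(1+K^b(z))^{-1}\|\le C
$$

inside the circle. Since $|z-\tau|\ge\rho^2/2$ on $Z_b(\gamma)$, this is the required bound for small $\rho$. For $\rho$ bounded away from zero, the bound follows as in Lemma 6.1, because all the limit pairs are physical. ∎

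### 6.3. Generic coupling constants

Let $c\ne*$ be a partition. Suppose that either $c=o$ and $\tau=0$, or $\tau<0$ is not a threshold of $H^c$. Let the potentials with $\beta\le c$ be fixed and real. Let all the others be linear functions of $g\in\mathbb C^m$.

Let $\mathcal G$ be the intersection of a ball $|g|<g_0$ with a closed convex cone having interior points. Assume that (Q) holds for $g\in\mathcal G$. Put $\sigma=0$ if $\tau=0$, and $\sigma=2$ if $\tau<0$.

Call a set *thin* if it is contained in a finite union of proper analytic subsets of connected open sets in $\mathbb C^m$. A thin set meets $\mathbb R^m$ in a null set, and it is countable when $m=1$. It has zero $(2m-1)$-dimensional Hausdorff measure. Hence a relatively closed thin set does not disconnect a domain.

**Lemma 6.3.** *There is a relatively closed thin set $\mathcal E\subset\mathcal G$, not containing $0$, with the following property. For $g\in\mathcal G\setminus\mathcal E$, all partitions have property $U_\sigma$, and the threshold pair is regular for every $b\not\le c$.*

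*Proof.* The partitions $b\le c$ have property $U_\sigma$, trivially or by Lemma 6.2. Let $b\not\le c$, and suppose that a set $\mathcal E'$ with the stated properties has been found for all $a<b$.

The values of $g$ in the ball for which all $a<b$ have property $U_\sigma$ form an open set. Since $\operatorname{int}\mathcal G\setminus\mathcal E'$ is connected and dense in $\mathcal G$, one component $\Omega$ of this open set contains $\mathcal G\setminus\mathcal E'$. In particular $0\in\Omega$.

On $\Omega$ the fibre inverses are holomorphic in $g$, with locally uniform constants $M$. So the operator $Y(g)$ of the threshold pair is a holomorphic family of compact operators. If $1+Y(0)$ is injective, the analytic Fredholm theorem shows that $1+Y(g)$ is invertible outside a proper analytic subset of $\Omega$. We add to $\mathcal E'$ the points of this subset that lie in $\mathcal G$. Lemma 6.1 then completes the induction.

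It remains to treat $g=0$, where only the potentials with $\beta\le c$ are present. Let $(1+K^b(\tau))\varphi=0$ with $\varphi=G\psi\ne0$. For a chain $\mathbf a$, let $j(\mathbf a)\ge1$ be the first index with $a_j\le c$. Consider a pair with $\beta\le b$ and $\beta\le c$, and put $j=j(\mathbf a)$.

* If $\beta\le a_j$, the chain $\beta\vee\mathbf a$ has the same members $a_0,\dots,a_j$.
* If $\beta\not\le a_j$, its member of index $j-1$ is $\beta\vee a_j\le c$. Thus $j(\beta\vee\mathbf a)<j$.

Choose a nonzero component with $j=j(\mathbf a)$ maximal. The components with the same $a_0,\dots,a_j$ then satisfy a closed homogeneous system. For fixed $q_1,\dots,q_j$, the operator of this system is $1+K^{a_j}(\tau-q_1^2-\dots-q_j^2)$. It is invertible by (6.1) and property $U_\sigma$ for $a_j$. Hence these components vanish, which is a contradiction. ∎

## 7. Analytic continuation of the resolvent

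We now take $b=*$. A function $f\in\mathcal O$ is regarded as a family with a single nonzero component, in a fixed chain.

**Proposition 7.1.** *Let the potentials be real. Suppose that, for some $\delta$, all pairs $(\gamma,z)$ with $\gamma$ a $\delta$-configuration and $z\in Z_*(\gamma)$ are admissible. Then, for some $C$, the function $F$ extends meromorphically to $\Re_C(\tau)$ and is given there by*

$$
F(z)=\bigl[\,G(z)(1+Y(z))^{-1}f,\ h\,\bigr]. \tag{7.1}
$$

*The poles lie in a discrete set independent of $f$ and $h$, and the principal parts have finite rank.*

*If all proper partitions have property $U_\sigma$ and the threshold pair is regular, then the resolvent has a bounded continuation around $\tau$.*

*Proof.* For $z\in\Re_C(\tau)$ put $\rho=|z-\tau|^{1/2}$. Let $\theta_z$ be the continuous function that equals $\theta_0$ on $[\delta,\infty)$, is linear in $\ln r$ on $[\rho,\delta]$, and equals

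$$
\tfrac12\bigl(\pi-\arg(z-\tau)\bigr)
$$

on $(0,\rho]$. If $C$ is large, (1.1) implies $\rho<\delta$ and $r|\theta_z'|\le\eta_0$. So $\gamma_z=(\theta_z,\eta_0,\rho)$ is a $\delta$-configuration. It depends continuously on the point $z$ of the Riemann surface, and $z$ is the centre of the disc $Z_*(\gamma_z)$.

For fixed $\gamma_z$, the operators $G$ and $Y$ are holomorphic in the energy inside this disc. Hence $1+Y$ is either nowhere invertible there or has a meromorphic inverse with finite rank principal parts. By Lemma 4.3, the same alternative holds for neighbouring points $z$, and the corresponding functions (7.1) agree where both are defined.

On the ray $\arg(z-\tau)=\pi-2\eta_0B_0$ we have $\theta_z=\theta_0$, so the pair is physical. By Lemma 5.2 it is regular, and (7.1) is the matrix element of the resolvent. As $\Re_C(\tau)$ is connected, the local functions form the required continuation.

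The last assertion follows from Lemma 6.1 and (4.3). ∎

**Theorem 7.2.** *Let $N\ge2$, let the masses be arbitrary, and let the real potentials $V_\beta$ satisfy (2.1). There is a closed countable set $\mathcal E\subset[0,\infty)$, not containing $0$, such that for every $g\in[0,\infty)\setminus\mathcal E$ the resolvent of $H_0+g\sum_\beta V_\beta$ has a bounded continuation around the break-up threshold $\tau=0$.*

*Let $N$ be odd and $f(0)h(0)\ne0$. Then, for all but countably many $g\ge0$, the branches $F(ze^{2\pi in})$, $n\in\mathbb Z$, are pairwise different.*

*Proof.* Let $\mathcal G=\{|g|<g_0,\ \operatorname{Re}g\ge0,\ \operatorname{Im}g\ge0\}$. A normalized eigenfunction $u$ of $H^a$ with eigenvalue $z\in Q$ would satisfy

$$
g\sum\nolimits_{\beta\le a}\langle V_\beta u,u\rangle=z-\langle P^2u,u\rangle\in Q .
$$

This is impossible, since no real multiple of $g$ lies in $Q$. So (Q) holds. Apply Lemma 6.3 with $c=o$ and $m=1$, and then Proposition 7.1. Doing this on each interval $[n,n+1]$, with $g_0=n+2$, gives the first assertion.

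For the second, fix $g_0$. By Lemma 6.1, formula (7.1) defines a function $F_g(z)$ for $g$ in a connected open set containing all nonexceptional points of $\mathcal G$. It is holomorphic in $g$, and the constant $C$ is locally uniform.

Fix $n\ne0$. By the identity theorem, the relation $F_g(ze^{2\pi in})\equiv F_g(z)$ holds either for all $g$ in this open set or only on a discrete subset. For $g=0$,

$$
F_0(z)=\int_0^\infty\frac{\varrho(E)\,dE}{E-z},\qquad\varrho(E)=\tfrac12E^{(3N-5)/2}\int_{S^{3N-4}}(fh)(\sqrt E\,\omega)\,d\omega .
$$

For odd $N$, the function $\varrho$ is holomorphic near $E=0$ and is not identically zero. Hence $F_0(ze^{2\pi in})-F_0(z)=2\pi in\,\varrho(z)\not\equiv0$. The relation can therefore hold only for countably many pairs $(g,n)$. ∎

**Theorem 7.3.** *Let $N\ge2$ and let the masses be arbitrary. For each pair $\beta$, let $W_{\beta,i}$ be finitely many nonnegative potentials satisfying (2.1), and put $V_\beta=\sum_ig_{\beta,i}W_{\beta,i}$. Then, for Lebesgue almost all real $(g_{\beta,i})$, the resolvent of $H$ has a bounded continuation around every threshold $\tau\le0$.*

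*Proof.* Given a threshold $\tau$, choose a minimal partition $c\ne*$ such that $\tau$ is an eigenvalue of $H^c$. Then $\tau$ is not a threshold of $H^c$, and $c=o$ if $\tau=0$. It is enough to treat one partition $c$ at a time.

Fix the real coefficients with $\beta\le c$, and fix an eigenvalue $\tau\le0$ of $H^c$ that is not one of its thresholds. Let the remaining coefficients vary in the cone $\operatorname{Im}g_{\beta,i}\le0$. Then $\operatorname{Im}\langle H^au,u\rangle\le0$, so (Q) holds. By Lemma 6.3 and Proposition 7.1, with $g_0=1,2,\dots$, the bounded continuation around $\tau$ exists for almost all real values of the remaining coefficients.

The operator $H^c$ has at most countably many eigenvalues. Hence the set of $g$ for which the conclusion fails at some such eigenvalue has null sections.

To apply Fubini's theorem, we check that this set is measurable. For fixed $C$, the pairs $(g,\tau)$ admitting a bounded continuation with constant $C$ form a closed set, by Montel's theorem. The pairs for which $\tau$ is an eigenvalue of a given $H^a$ form a countable union of closed sets. Indeed, take the eigenfunction in the unit ball of the domain of $P^2$, require one of its coefficients in a fixed basis to have modulus at least $1/n$, and use weak compactness. The set in question is therefore the projection of a Borel set, and so is Lebesgue measurable. ∎

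**Theorem 7.4.** *Let $N=3$ and let the real potentials satisfy (2.1). For every threshold $\tau\le0$ there is $C$ such that $F$ extends meromorphically to $\Re_C(\tau)$, with poles of finite rank. No assumption on zero energy resonances or eigenvalues is needed.*

*Proof.* We verify the admissibility required in Proposition 7.1. A negative $\tau$ is not a threshold of a pair, so in that case Lemmas 6.2 and 6.1 apply.

Let $\tau=0$. It suffices to show that, for small $\delta$, the operator $1+K^\beta(\zeta)$ is injective for all $\delta$-configurations and all $\zeta\in Z_\beta(\gamma)$. Lemma 4.4 and the Neumann series then bound the inverses on the fibres $r_1\ge\rho$ of any fixed configuration. For $\rho$ bounded away from zero, injectivity follows from Lemmas 4.4 and 5.2, as in Lemma 6.1. It remains to treat $\rho$ below a constant independent of $\delta$.

Write $\zeta=-\kappa^2$ with $\kappa$ close to $\rho e^{-i\theta(\rho)}$, and take $e_1=e_\beta$. By (4.1), a solution of $\varphi=-K^\beta(\zeta)\varphi$ extends to a bounded holomorphic function on $|\operatorname{Im}p|<\mu$. The function

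$$
S_p(t)=\int_{S^2}v_\beta(p-t\omega)\,\varphi(t\omega)\,d\omega
$$

is even and holomorphic for $|\operatorname{Im}t|<\mu$. Hence $(K^\beta\varphi)(p)$ is one half of the integral of $t^2S_p(t)/(t^2+\kappa^2)$ over the curve $t=xe^{-i\theta(|x|)}$, $x\in\mathbb R$.

The pole $-i\kappa$ lies below this curve and $i\kappa$ lies above it. To see this, replace $\theta$ by $u\theta$, $0\le u\le1$, and rotate $\kappa$ accordingly. By the estimate (6.2), the poles never meet the curve. Moving the curve down, we obtain

$$
(K^\beta\varphi)(p)=\frac12\int_{\operatorname{Im}t=-\mu/2}\frac{t^2S_p(t)}{t^2+\kappa^2}\,dt-\frac{\pi\kappa}2\,S_p(i\kappa).
$$

Denote the right side by $(T(\kappa)\varphi)(p)$. It does not depend on $\theta$. It is holomorphic for $|\operatorname{Im}p|<3\mu/2$ and decreases at infinity. So $T(\kappa)$, $|\kappa|<\mu/2$, is a holomorphic family of compact operators on the bounded holomorphic functions in $|\operatorname{Im}p|<\mu$.

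When $\operatorname{Re}\kappa>0$ and $-\kappa^2\in Q$, this is the undeformed operator, and $1+T(\kappa)$ is injective by Lemma 5.1. By the analytic Fredholm theorem, it is injective for $0<|\kappa|<\kappa_0$, where $\kappa_0$ does not depend on $\delta$. ∎

## 8. On the scope of the results

Formula (7.1) reduces the search for resonances near a threshold, on any sheet, to the eigenvalue $-1$ of a compact operator. The sheet enters only through the number of turns of $\Gamma_\theta$. Under the hypotheses of Theorems 7.2 and 7.3 there are no poles in $\Re_C(\tau)$ at all. Thus neither embedded eigenvalues nor resonances on any fixed sheet accumulate at $\tau$. Theorem 7.2 preserves the symmetries of the potentials, so it also applies to identical particles.

Exceptional coupling constants cannot be removed from Theorem 7.2. When the Efimov effect occurs [17], three-body eigenvalues accumulate at zero, and a bounded continuation is impossible. Theorem 7.4 shows that for $N=3$ a meromorphic continuation survives. For $N\ge4$ such eigenvalues become accumulating thresholds, and we make no assertion in that case.

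The results are local: the radius in (1.1) decreases exponentially with the number of the sheet, and we do not claim that this rate is optimal. We have not determined the order of branching at zero for even $N$. Nor have we treated the complex branch points generated by resonances of subsystems.

## References

[1] A. K. Motovilov, Representations for the three-body T-matrix, scattering matrices and resolvent in unphysical energy sheets, Math. Nachr. 187 (1997), 147–210.

[2] L. D. Faddeev, Mathematical aspects of the three-body problem in quantum scattering theory, Trudy Mat. Inst. Steklov 69 (1963).

[3] O. A. Yakubovsky, On the integral equations in the theory of N particle scattering, Sov. J. Nucl. Phys. 5 (1967), 937.

[4] E. Balslev and J. M. Combes, Spectral properties of many-body Schrödinger operators with dilatation-analytic interactions, Commun. Math. Phys. 22 (1971), 280–294.

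[5] W. Hunziker, Distortion analyticity and molecular resonance curves, Ann. Inst. H. Poincaré Phys. Théor. 45 (1986), 339–358.

[6] C. Gérard, Distortion analyticity for N-particle Hamiltonians, Helv. Phys. Acta 66 (1993), 216–225.

[7] I. M. Sigal, Complex transformation method and resonances in one-body quantum systems, Ann. Inst. H. Poincaré Phys. Théor. 41 (1984), 103–114.

[8] S. Nakamura, Distortion analyticity for two-body Schrödinger operators, Ann. Inst. H. Poincaré Phys. Théor. 53 (1990), 149–157.

[9] E. Balslev, Analytic scattering theory for many-body systems below the smallest three-body threshold, Commun. Math. Phys. 77 (1980), 173–210.

[10] J. Dereziński, Existence and analyticity of many-body scattering amplitudes at low energies, J. Math. Phys. 28 (1987), 1080–1088.

[11] E. Skibsted and X. P. Wang, Spectral analysis of N-body Schrödinger operators at two-cluster thresholds, arXiv:2304.11904.

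[12] J. H. Hetherington and L. H. Schick, Exact multiple-scattering analysis of low-energy elastic K⁻–d scattering with separable potentials, Phys. Rev. 137 (1965), B935.

[13] S. M. Dawid, M. H. E. Islam, R. A. Briceño and A. W. Jackura, Evolution of Efimov states, arXiv:2309.01732.

[14] J. Sjöstrand and M. Zworski, Complex scaling and the distribution of scattering poles, J. Amer. Math. Soc. 4 (1991), 729–769.

[15] I. M. Sigal, Mathematical foundations of quantum scattering theory for multiparticle systems, Mem. Amer. Math. Soc. 209 (1978).

[16] M. S. Baouendi and F. Treves, A property of the functions and distributions annihilated by a locally integrable system of complex vector fields, Ann. of Math. 113 (1981), 387–421.

[17] D. R. Yafaev, On the theory of the discrete spectrum of the three-particle Schrödinger operator, Math. USSR-Sb. 23 (1974), 535–559.

[18] R. Froese and I. Herbst, Exponential bounds and absence of positive eigenvalues for N-body Schrödinger operators, Commun. Math. Phys. 87 (1982), 429–447.
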